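\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand\enu[1]{\smallskip\newline\noindent{\rm(#1)}}

\begin{document}

\title{On simple groups orbit equivalent to free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple group which is orbit equivalent to the free group
$\F_2$ and has no loxodromic elements in any action on a hyperbolic
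space. In particular, acylindrical hyperbolicity of countable groups is
not a measure equivalence invariant.
\end{abstract}


\maketitle

\section*{Introduction}

The $L^2$-Betti numbers of a countable group can be recovered from the
orbit equivalence relation of any of its free probability measure
preserving actions. This is a theorem of Gaboriau~\cite{Ga2}; for the
algebraic approach see Sauer~\cite{S} and Neshveyev and
Rustad~\cite{NR}. It raises the question of how much else the orbits
remember, and the basic test case is that of the groups measure
equivalent to a nonabelian free group. Examples of such groups were
given in \cite{Ga3,BTW,Al,CGMT}. As far as we know, all the examples
found so far are acylindrically hyperbolic. There are reasons to suspect
that this is no accident. The condition $\beta_1^{(2)}(\Gamma)>0$ implies
acylindrical hyperbolicity for finitely presented groups that map onto
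$\Z$~\cite{Os1}, and the condition $H^2_b(\Gamma,\ell^2\Gamma)\ne0$,
which all acylindrically hyperbolic groups satisfy, is invariant under
measure equivalence~\cite{MS}. Osin asked in~\cite{Os2} whether
acylindrical hyperbolicity is itself such an invariant.

We answer this question in the negative. We show that $\F_2$, and more
generally $G*\F_2$ for any countable group $G$, is orbit equivalent to a
group $\Gamma$ with the following two properties. Every element of
$\Gamma$ is a product of at most $20$ conjugates of any given nontrivial
element and its inverse, so that $\Gamma$ is simple. And no action of
$\Gamma$ on a hyperbolic space has a loxodromic element, which is
property~(NL) of~\cite{BFG}. The closest earlier results are the simple
groups of Burger and Mozes~\cite{BM}, which are measure equivalent to
$\F_2\times\F_2$, and the simple groups with positive first $L^2$-Betti
number of Osin and Thom~\cite{OT}, which are not known to be treeable.

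We build $\Gamma$ by iterated amalgamation along cyclic subgroups. That
treeability survives such an amalgamation, provided the edge group is a
measure free factor on one side, is an idea of Gaboriau~\cite{Ga3}. What
we add is a rule for rerouting a tree along many overlapping lines at
once, which allows us to attach groups of arbitrarily small first
$L^2$-Betti number. Our groups are not finitely generated, and we do not
settle Osin's question for finitely generated groups.

\bigskip

\section{Invariant random trees}

Graphs may have loops and multiple edges, and both count as cycles. If
the vertex set of a graph $Y$ contains a group $\Gamma$ and
$H\subset\Gamma$ is a subgroup, we denote by $Y/H$ the graph obtained by
collapsing every coset $\gamma H$ to one vertex and keeping all the
edges.

By an action we mean a measure preserving action of a countable group
$\Gamma$ on a standard probability space $(X,\mu)$, and null sets are
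ignored. Assume that the action is free. For a subgroup $H$ we denote by
$R_H$ its orbit equivalence relation. We identify $\Gamma$ with the orbit
of $\omega\in X$ by $\gamma\mapsto\gamma^{-1}\omega$, so that the
$R_H$-classes become the cosets $\gamma H$. A graphing of a subrelation
of $R_\Gamma$ is then a Borel family $T=(T_\omega)_{\omega\in X}$ of
graphs with vertex set $\Gamma$ such that
$T_{\gamma\omega}=\gamma T_\omega$. We call such a family an invariant
random graph, and write $R_T$ for the relation it generates. Our graphs
will be oriented, and the cost of $T$ is the expected number of edges
terminating at $1\in\Gamma$. If $T_\omega/H$ is a tree for almost every
$\omega$, then $T$ is a treeing of $R_T$ and
$$
R_\Gamma=R_H*R_T
$$
is a free product of equivalence relations, see~\cite{Ga1}. To compute
costs we shall use the mass transport principle: if
$F\colon\Gamma\times\Gamma\times X\to[0,+\infty]$ is Borel and invariant
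under the diagonal action, then
\begin{equation} \label{emtp}
\int_X\sum_{\delta\in\Gamma}F(1,\delta,\omega)\,d\mu(\omega)
=\int_X\sum_{\gamma\in\Gamma}F(\gamma,1,\omega)\,d\mu(\omega).
\end{equation}

\medskip

We start with a deterministic construction. Let $\TT$ be a countable
oriented tree. By a line we mean a bi-infinite directed path in $\TT$.
Let $\LL$ be a countable set of lines and $f\colon\LL\to\N$ a function.
We call an edge $e$ of a line $\ell\in\LL$ a \emph{pivot} of $\ell$ if
$f(\ell')>f(\ell)$ for every other line $\ell'\in\LL$ containing $e$. An
edge is a pivot of at most one line. We say that $f$ is admissible if
both halves of every $\ell\in\LL$ contain infinitely many pivots
of~$\ell$.

\begin{lemma} \label{ltree}
Assume $f$ is admissible. Add to $\TT$ a new vertex $v_\ell$ for every
$\ell\in\LL$, and for every pivot $e$ of $\ell$ move the initial vertex
of $e$ to $v_\ell$, keeping its terminal vertex. Then the resulting graph
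$\TT_f$ is a tree.
\end{lemma}

\begin{proof}
The pivots of $\ell$ cut $\ell$ into finite segments, possibly of length
zero. In $\TT_f$ the vertex $v_\ell$ is joined by one edge to the first
vertex of each of these segments, and to nothing else.

We show by induction on $f(\ell)$ that all vertices of $\ell$ lie in the
component of $v_\ell$. It suffices to check that the two ends of an edge
$e$ inside a segment of $\ell$ remain connected. If $e$ is not a pivot,
it has not been moved. Otherwise it is a pivot of a line $\ell'$ with
$f(\ell')<f(\ell)$, and the inductive assumption applies. It follows that
the two ends of every edge of $\TT$ are connected in $\TT_f$, so $\TT_f$
is connected.

Suppose $\TT_f$ contains a simple cycle. It has to pass through some of
the new vertices. Among these choose $v_\ell$ with $f(\ell)$ maximal. The
two neighbours $w$ and $w'$ of $v_\ell$ on the cycle lie in different
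segments of $\ell$, so they are separated in $\TT$ by a pivot $e$ of
$\ell$. The rest of the cycle is a path from $w$ to $w'$. Replace each of
its passages through a vertex $v_{\ell'}$ by the subpath of $\ell'$ with
the same endpoints. We get a path from $w$ to $w'$ in $\TT$, every edge
of which either is not a pivot or lies on a line $\ell'\ne\ell$ with
$f(\ell')\le f(\ell)$. Such a path cannot contain $e$, which is a
contradiction.
\end{proof}

Equip $\N=\{1,2,\dots\}$ with the probability measure giving mass
$2^{-j}$ to $j$, and $\N^\LL$ with the product measure.

\begin{lemma} \label{lrandom}
Assume that every edge of $\TT$ lies on at most $m<\infty$ lines of
$\LL$, and that any two different lines of $\LL$ have finite
intersection. Then almost every $f\in\N^\LL$ is admissible.
\end{lemma}

\begin{proof}
Fix $\ell\in\LL$ and a half of $\ell$. By the assumptions we can choose
edges $e_1,e_2,\dots$ on this half such that no other line of $\LL$
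contains two of them. Conditionally on $f(\ell)=j$, the events that $e_i$
is a pivot of $\ell$ are independent and have probability at least
$2^{-jm}$. Hence almost surely infinitely many of them occur.
\end{proof}

We shall apply this to the standard virtually free approximations of the
lamplighter groups. Let $p$ be a prime and $n\ge2$. Consider the group
$A=(\Z/p\Z)^n$ with basis $a_1,\dots,a_n$, its subgroup
$C=\gen{a_2,\dots,a_n}$, and the HNN extension
$$
\Lambda(p,n)=\gen{A,x\mid xa_ix^{-1}=a_{i+1},\ 1\le i<n}.
$$
Put $y=a_1x$. The Bass--Serre tree $\TT$ of $\Lambda=\Lambda(p,n)$ has
vertex set $\Lambda/A$ and edge set $\Lambda/C$, and the edge $\lambda C$
goes from $\lambda A$ to $\lambda xA$, see~\cite{Se}. The tree is locally
finite, and $A\cap xAx^{-1}=C$.

Write $s\in\{x,y\}$ as $s=a_1^\eps x$ with $\eps\in\{0,1\}$. To a coset
$\lambda\gen s$ we associate the line with vertices $\lambda s^iA$ and
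edges $\lambda s^ia_1^\eps C$, $i\in\Z$. Note that $\gamma\mapsto\gamma A$
is a bijection from the coset onto the vertex set of its line. We thus
get a family of lines indexed by $\Lambda/\gen x\sqcup\Lambda/\gen y$,
and every edge lies on at most $2|C|$ of them.

\begin{lemma} \label{llines}
Two lines with different indices have at most $n$ common edges.
\end{lemma}

\begin{proof}
Let $s=a_1^\eps x$ and $s'=a_1^{\eps'}x$. Assume that the lines of
$\lambda\gen s$ and $\lambda'\gen{s'}$ have $n+1$ common edges. Their
intersection is a directed path, so we may choose the representatives
$\lambda$ and $\lambda'$ such that
$$
b_i:=s^{-i}\lambda^{-1}\lambda's'^{\,i}\in A\ \ \hbox{for}\ \
0\le i\le n+1.
$$
Then $xb_{i+1}x^{-1}=a_1^{-\eps}b_ia_1^{\eps'}$, and this element belongs
to $A\cap xAx^{-1}=C$. Identify $A$ with the additive group of
polynomials in $u$ over $\Z/p\Z$ of degree less than $n$, by
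$a_i\mapsto u^{i-1}$. The last identity becomes
$b_i=ub_{i+1}+(\eps-\eps')$, whence
$$
b_0=u^{n+1}b_{n+1}+(\eps-\eps')(1+u+\dots+u^n).
$$
Since $b_0$ has degree less than $n$, we get first $\eps=\eps'$ and then
$b_0=0$. Thus $s=s'$ and $\lambda=\lambda'$.
\end{proof}

Now let $H$ be a countable group and let $g,h\in H$ be elements of
infinite order. Define
\begin{equation} \label{estep}
H'=\gen{H,\Lambda(p,n),z\mid x=g,\ y=zhz^{-1}}.
\end{equation}
This is the fundamental group of a graph of groups with two vertices and
two edges, both edge groups being infinite cyclic. In particular, $H$ and
$\Lambda=\Lambda(p,n)$ embed into $H'$, and the subgroup they generate is
$H*_{\gen x}\Lambda$.

\begin{proposition} \label{pStep}
Let $\Gamma$ be a countable group containing $H'$. Consider the shift
action of $\Gamma$ on
$$
[0,1]^\Gamma\times\N^{\Gamma/\gen x\sqcup\Gamma/\gen y}.
$$
There is an invariant random graph $T$ on $\Gamma$, defined over this
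space, such that
\enu{i} almost surely $T/H$ is a forest, and two cosets of $H$ lie in the
same component if and only if they are contained in the same coset of
$H'$;
\enu{ii} the cost of $T$ is $(p-1)p^{-n}$.
\end{proposition}

\begin{proof}
Denote a point of the space by $(U,f)$. Consider the oriented graph with
vertex set $\Gamma/A$ and edge set $\Gamma/C$, in which $\gamma C$ goes
from $\gamma A$ to $\gamma xA$. It is a disjoint union of copies of $\TT$
indexed by $\Gamma/\Lambda$, and its lines are indexed by
$\Gamma/\gen x\sqcup\Gamma/\gen y$. By Lemmas~\ref{lrandom}
and~\ref{llines}, almost surely $f$ is admissible on every copy.

We modify this graph as follows. Add the elements of $\Gamma$ as new
vertices. Let $e$ be a pivot of the line of a coset of $\gen s$,
$s\in\{x,y\}$, and let $\gamma$ be the unique element of this coset such
that $e$ terminates at $\gamma A$. Move the initial vertex of $e$ to
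$\gamma\in\Gamma$ if $s=x$, and to $\gamma z\in\Gamma$ if $s=y$. We get a
graph $Y$ with vertex set $\Gamma\sqcup\Gamma/A$ and edge set $\Gamma/C$,
which depends equivariantly on $f$.

Since $x=g$ and $yz=zh$, all pivots of the line of $\gamma\gen x$ now
start in $\gamma H$, and all pivots of the line of $\gamma\gen y$ start in
$\gamma zH$. Let $B$ be the graph with vertex set
$\Gamma/\Lambda\sqcup\Gamma/H$ and edge set
$\Gamma/\gen x\sqcup\Gamma/\gen y$, in which $\gamma\gen x$ joins
$\gamma\Lambda$ to $\gamma H$, and $\gamma\gen y$ joins $\gamma\Lambda$ to
$\gamma zH$. This is a disjoint union of copies of the Bass--Serre tree
of \eqref{estep}, one for each coset of $H'$. The graph $Y/H$ is obtained
from $B$ by replacing every vertex $\gamma\Lambda$, together with the
edges at it, by the corresponding tree $\TT_f$ of Lemma~\ref{ltree}, where
$v_\ell$ is identified with the other end of the edge $\ell$ of $B$.
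Therefore $Y/H$ is a forest with one component for each coset of $H'$.

\smallskip

Next we remove the vertices in $\Gamma/A$. Each such vertex $v$ has
finite degree in $Y$, and by Lemma~\ref{ltree} it is at a finite distance
$d(v)\ge1$ from the set $\Gamma$. Label an edge $\gamma C$ by
$\min_{c\in C}U(\gamma c)$. Almost surely all the labels are different.
Among the edges joining $v$ to a vertex at distance $d(v)-1$ from
$\Gamma$, let $v$ choose the one with the smallest label. No edge is
chosen by two vertices, and the chosen edges form a spanning forest of
$Y$ each component of which contains exactly one element of $\Gamma$.
Contracting these components we obtain an invariant random graph $T$ on
$\Gamma$, whose edges are the edges of $Y$ that were not chosen. As $T/H$
is obtained from the forest $Y/H$ by contracting edges, (i) holds.

\smallskip

It remains to compute the cost. Let $q$ be the probability that the edge
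$C\in\Gamma/C$ is chosen. Applying \eqref{emtp} to the indicator of the
event that $\gamma C$ is chosen by the vertex $\delta A$, we get
$q|A|=|C|$. Applying it to the indicator of the event that $\gamma C$ is
an edge of $T$ terminating at $\delta$, we see that $1-q$ equals $|C|$
times the cost of $T$. Thus the cost is
$$
\frac{1-q}{|C|}=\frac1{|C|}-\frac1{|A|}=(p-1)p^{-n},
$$
which proves (ii).
\end{proof}

\bigskip

\section{Simple groups and their $L^2$-Betti numbers}

For an isometry $g$ of a metric space $(Z,d)$ we denote by
$$
\tau(g)=\lim_{j\to\infty}\frac1j\,d(o,g^jo)
$$
its stable translation length. It does not depend on $o\in Z$, it is
invariant under conjugation, and it satisfies $\tau(g)\le d(o,go)$ and
$\tau(g^j)=j\tau(g)$ for $j\ge1$. When $Z$ is a geodesic Gromov hyperbolic
space, $g$ is called loxodromic if $\tau(g)>0$.

We can now state the main theorem.

\begin{theorem} \label{tMain}
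Let $G$ be a countable group containing an element of infinite order, and
let $t\in(0,+\infty]$. Then there exist a countable group
$\Gamma\supset G$ and a free ergodic action of $\Gamma$ with the
following properties:
\enu{i} $R_\Gamma=R_G*R_T$ for a treeing $T$ of cost $t$; if $G$ is not
virtually cyclic, then $R_G$ is ergodic;
\enu{ii} if $\gamma\in\Gamma$ and $\gamma\ne1$, then every element of
$\Gamma$ is a product of at most $20$ conjugates of $\gamma^{\pm1}$; in
particular, $\Gamma$ is simple;
\enu{iii} no element of $\Gamma$ is loxodromic in any isometric action of
$\Gamma$ on a geodesic hyperbolic space.
\end{theorem}

For part (iii) we need the following estimate, which combines standard
facts about hyperbolic spaces, see \cite{BH,CDP}.

\begin{lemma} \label{lhyp}
For every geodesic hyperbolic space $Z$ there is a constant $K$ with the
following property. If $a$ and $x$ are isometries of $Z$ such that $a$
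and $xax^{-1}$ generate a finite group, then $\tau(ax)\le\tau(x)+K$.
\end{lemma}

\begin{proof}
Let $\delta$ be a constant for which $Z$ satisfies the four point
inequality. We write $O(1)$ for quantities bounded in terms of $\delta$
alone. A finite group of isometries of $Z$ has an orbit of diameter
$O(1)$, namely the orbit of a quasi-centre of any of its orbits, see
\cite[Section~III.$\Gamma$.3]{BH}. Hence there is $o\in Z$ such that $a$
moves both $o$ and $x^{-1}o$ by $O(1)$. Let $m$ be the midpoint of a
geodesic from $x^{-1}o$ to $o$. Geodesics with close endpoints have close
midpoints, so $d(m,am)=O(1)$.

Put $d_j=d(o,x^jo)$. The points $m$ and $xm$ are the midpoints of the two
sides at $o$ of a geodesic triangle with vertices $x^{-1}o$, $o$, $xo$,
whose sides have lengths $d_1$, $d_1$, $d_2$. Comparing this triangle
with a tripod we get
$$
d(m,xm)\le\max\{d_2-d_1,0\}+O(1).
$$

We claim that $c:=d_2-d_1-2\delta\le\tau(x)$. We may assume that $c>0$.
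The four point inequality for $o$, $xo$, $x^2o$, $x^jo$ gives
$$
\max\{d_{j-2},d_j\}\ge d_{j-1}+c\ \ \hbox{for}\ \ j\ge3.
$$
As $d_2\ge d_1+c$, it follows by induction that $d_j\ge d_{j-1}+c$ for
all $j\ge2$, which proves the claim. We conclude that
$$
\tau(ax)\le d(m,axm)\le d(m,am)+d(m,xm)\le\tau(x)+O(1).
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tMain}]
We define groups $G=\Gamma_0\subset\Gamma_1\subset\dots$ and put
$\Gamma=\cup_k\Gamma_k$. Given $\Gamma_k$, we choose elements
$g_k,h_k\in\Gamma_k$ of infinite order, a prime $p_k\in\{2,3\}$ and an
integer $n_k\ge2$, and we let $\Gamma_{k+1}$ be the group \eqref{estep}
constructed from $H=\Gamma_k$ and these data. We denote by $x_k$ and
$y_k$ the elements $x$ and $y$ of $\Lambda_k=\Lambda(p_k,n_k)$.

Since every $\Gamma_k$ is countable, by a diagonal enumeration we can
arrange that
\begin{itemize}
\item[(a)] for all $g,h\in\Gamma$ of infinite order and all
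$p\in\{2,3\}$ there is $k$ such that $(g_k,h_k,p_k)=(g,h,p)$.
\end{itemize}
We also want the numbers $c_k=(p_k-1)p_k^{-n_k}$ to satisfy
\begin{itemize}
\item[(b)] $\sum_kc_k=t$.
\end{itemize}
If $t=+\infty$, take $n_k=2$ for all $k$. Otherwise put
$r_k=t-\sum_{j<k}c_j$ and let $n_k\ge2$ be the smallest integer for which
$c_k<r_k$. Then $c_k\ge\min\{2/9,r_k/3\}$, so $r_k\to0$.

\smallskip

To prove (i), consider the shift action of $\Gamma$ on
$$
X=[0,1]^\Gamma\times\prod_{k=0}^\infty
\N^{\Gamma/\gen{x_k}\sqcup\Gamma/\gen{y_k}}.
$$
It is free because of the first factor. A subgroup of $\Gamma$ acts
ergodically on $X$ as soon as all its orbits on the set of coordinates
are infinite. The stabilizers of the coordinates are cyclic, so this is
the case for every subgroup which is not virtually cyclic, and in
particular for $\Gamma$ itself.

Let $T_k$ be the invariant random graph given by Proposition~\ref{pStep}
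for the pair $\Gamma_k\subset\Gamma_{k+1}$, regarded as defined over $X$.
We claim that $(T_0\cup\dots\cup T_k)/G$ is a forest whose components
correspond to the cosets of $\Gamma_{k+1}$. For $k=0$ this is
Proposition~\ref{pStep}(i). For $k\ge1$ it follows by induction, since
our graph is obtained from the forest $T_k/\Gamma_k$ by replacing every
vertex by a tree. Hence $T=\cup_kT_k$ is such that $T/G$ is a tree, and
$R_\Gamma=R_G*R_T$. By Proposition~\ref{pStep}(ii) and (b), the cost of
$T$ is $t$.

\smallskip

Turning to (ii), observe that in $\Lambda(p,n)$ we have $a_1^p=1$ and
therefore
$$
y^p=(a_1x)^p=(a_1xa_1^{-1})(a_1^2xa_1^{-2})\cdots(a_1^pxa_1^{-p}).
$$
So if $g,h\in\Gamma$ have infinite order, then by (a) the element $h^p$
is a product of $p$ conjugates of $g$, for $p=2$ as well as for $p=3$.
It follows that $h=h^3h^{-2}$ is a product of five conjugates of
$g^{\pm1}$.

Let now $\gamma\in\Gamma_k$ be a nontrivial element of finite order. Then
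$\gamma\notin\gen{x_k}$, and also $y_k\notin\gen{x_k}$. Hence
$\gamma y_k$ and $\gamma y_k\gamma y_k^{-1}$ are cyclically reduced words
of lengths $2$ and $4$ in $\Gamma_k*_{\gen{x_k}}\Lambda_k$, and so they
have infinite order. This shows two things. First, since
$\gamma=(\gamma y_k)y_k^{-1}$, every element of $\Gamma$ is a product of
at most two elements of infinite order. Second, for every $\gamma\ne1$
there is an element of infinite order which is a product of at most two
conjugates of $\gamma$. Altogether we get the bound $2\cdot5\cdot2=20$.

\smallskip

Finally, assume that $\Gamma$ acts isometrically on a geodesic hyperbolic
space, and let $K$ be the constant of Lemma~\ref{lhyp}. In
$\Lambda(p,n)$ the elements $a_1$ and $xa_1x^{-1}=a_2$ generate a finite
group, so $\tau(y_k)\le\tau(x_k)+K$ for all $k$. By (a) this means that
$$
\tau(h)\le\tau(g)+K\ \ \hbox{for all}\ \ g,h\in\Gamma\ \
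\hbox{of infinite order}.
$$
Taking $h=g^j$ and letting $j\to\infty$ we get $\tau(g)=0$. Elements of
finite order are not loxodromic either, so (iii) is proved.
\end{proof}

Two groups are called orbit equivalent if they have free ergodic actions
with the same orbits. Orbit equivalent groups are measure equivalent.

\begin{corollary} \label{cOE}
We have:
\enu{i} for $2\le m\le\infty$, every countable amenable group embeds into
a group which is orbit equivalent to $\F_m$ and has properties {\rm(ii)}
and {\rm(iii)} of Theorem~\ref{tMain};
\enu{ii} for every countable group $G$, the group $G*\F_2$ is orbit
equivalent to a group which contains $G$ and has these two properties.
\end{corollary}

\begin{proof}
Let $G$ be amenable. Replacing it by $G\times\Z$, we can apply the
theorem with $t=m-1$. By the theorem of Ornstein and Weiss~\cite{OW}, the
relation $R_G$ is generated by an aperiodic transformation, so it has a
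treeing of cost $1$. Together with $T$ this gives a treeing of
$R_\Gamma$ of cost $m$. Hjorth~\cite{H} proved that an ergodic
equivalence relation with a treeing of cost $m\in\N\cup\{\infty\}$ is
generated by a free action of $\F_m$. This gives (i).

\smallskip

In (ii) we may assume by (i) that $G$ is nontrivial. Apply the theorem to
$G'=G*\Z$ and $t=1$. Then $R_{G'}$ is ergodic. Split $T$ into countably
many partial isomorphisms $\phi_i\colon D_i\to E_i$, so that
$\sum_i\mu(D_i)=1$. By ergodicity there are partitions
$X=\bigsqcup_iD'_i=\bigsqcup_iE'_i$ and isomorphisms $D'_i\to D_i$ and
$E_i\to E'_i$ with graphs in $R_{G'}$. The compositions $D'_i\to E'_i$
together form an automorphism $\theta$ of $X$. After the
$R_{G'}$-classes are collapsed, the graph of $\theta$ coincides with $T$,
so on every $R_\Gamma$-class it is a tree. This means that $G'$ and
$\theta$ define a free action of $G'*\Z=G*\F_2$ whose orbit equivalence
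relation is $R_\Gamma$.
\end{proof}

An acylindrically hyperbolic group has a loxodromic element in some
action on a hyperbolic space. So part (i) of the corollary shows that
acylindrical hyperbolicity is invariant neither under measure equivalence
nor under orbit equivalence. Since there are continuum many finitely
generated amenable groups, it also shows that continuum many pairwise
nonisomorphic simple groups are orbit equivalent to $\F_2$.

It remains to record the $L^2$-Betti numbers of our groups.

\begin{corollary}
The group $\Gamma$ of Theorem~\ref{tMain} satisfies
$$
\beta_1^{(2)}(\Gamma)=\beta_1^{(2)}(G)+t\ \ \hbox{and}\ \
\beta_n^{(2)}(\Gamma)=\beta_n^{(2)}(G)\ \ \hbox{for}\ \ n\ge2.
$$
\end{corollary}

\begin{proof}
Put $R=R_\Gamma$. Let $EG$ be a contractible simplicial complex with a
free action of $G$, and identify $G$ with an orbit of vertices. Then
$\Gamma$ is a set of vertices of $\Gamma\times_GEG$. Denote by $\Sigma'$
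the simplicial $R$-complex with constant fiber $\Gamma\times_GEG$, and by
$\Sigma$ the complex obtained from it by adding the edges of $T$. Since
$T/G$ is a tree, $\Sigma$ is contractible.

By \cite[Proposition~2.1 and Theorem~2.3]{NR}, the $n$-th homology of
$L(R)\otimes_{\C[R]}C_\bullet(\Sigma)$ has dimension
$\beta^{(2)}_n(R)=\beta^{(2)}_n(\Gamma)$ over $L(R)$. For $\Sigma'$ the
corresponding dimension is $\beta^{(2)}_n(G)$, because induction from
$L(G)$ to $L(R)$ is exact and preserves dimensions~\cite{S}. The chain
complex of $\Sigma'$ is a direct summand of that of $\Sigma$ in each
degree. After tensoring with $L(R)$, the quotient is concentrated in
degree $1$, where its dimension is the cost $t$ of $T$. As $G$ is
infinite, $\beta_0^{(2)}(G)=0$, and the result follows from the long
exact sequence in homology.
\end{proof}

\begin{remark}
The group $\Gamma$ is a strictly increasing union of subgroups, so it is
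not finitely generated. This is inherent in the method. Each step keeps
the treeing constructed so far, and reroutes only edges of the group
being attached. To obtain a finitely generated example by a limit
procedure one would have to impose new relations on the old generators,
and Proposition~\ref{pStep} says nothing about that. We do not know
whether a finitely generated group measure equivalent to $\F_2$ can be
simple.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Al}
J. Alonso, {\em Measure free factors of free groups}, Groups Geom. Dyn.
{\bf 8} (2014), 1--21.

\bibitem{BFG}
S. H. Balasubramanya, F. Fournier-Facio, A. Genevois, {\em Property (NL)
for group actions on hyperbolic spaces}, preprint arXiv:2212.14292.

\bibitem{BH}
M. R. Bridson, A. Haefliger, {\em Metric spaces of non-positive
curvature}. Grundlehren der Mathematischen Wissenschaften, {\bf 319}.
Springer-Verlag, Berlin, 1999.

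\bibitem{BTW}
M. R. Bridson, M. Tweedale, H. Wilton, {\em Limit groups, positive-genus
towers and measure-equivalence}, Ergodic Theory Dynam. Systems {\bf 27}
(2007), 703--712.

\bibitem{BM}
M. Burger, S. Mozes, {\em Lattices in product of trees}, Publ. Math.
Inst. Hautes \'Etudes Sci. No. {\bf 92} (2000), 151--194.

\bibitem{CGMT}
C. T. Conley, D. Gaboriau, A. S. Marks, R. D. Tucker-Drob, {\em One-ended
spanning subforests and treeability of groups}, preprint
arXiv:2104.07431.

\bibitem{CDP}
M. Coornaert, T. Delzant, A. Papadopoulos, {\em G\'eom\'etrie et
th\'eorie des groupes}. Lecture Notes in Mathematics, {\bf 1441}.
Springer-Verlag, Berlin, 1990.

\bibitem{Ga1}
D. Gaboriau, {\em Co\^ut des relations d'\'equivalence et des groupes},
Invent. Math. {\bf 139} (2000), 41--98.

\bibitem{Ga2}
D. Gaboriau, {\em Invariants $\ell^2$ de relations d'\'equivalence et de
groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. No. {\bf 95} (2002),
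93--150.

\bibitem{Ga3}
D. Gaboriau, {\em Examples of groups that are measure equivalent to the
free group}, Ergodic Theory Dynam. Systems {\bf 25} (2005), 1809--1827.

\bibitem{H}
G. Hjorth, {\em A lemma for cost attained}, Ann. Pure Appl. Logic
{\bf 143} (2006), 87--102.

\bibitem{MS}
N. Monod, Y. Shalom, {\em Orbit equivalence rigidity and bounded
cohomology}, Ann. of Math. (2) {\bf 164} (2006), 825--878.

\bibitem{NR}
S. Neshveyev, S. Rustad, {\em On the definition of $L^2$-Betti numbers of
equivalence relations}, Internat. J. Algebra Comput. {\bf 19} (2009),
383--396.

\bibitem{OW}
D. S. Ornstein, B. Weiss, {\em Ergodic theory of amenable group actions.
I. The Rohlin lemma}, Bull. Amer. Math. Soc. (N.S.) {\bf 2} (1980),
161--164.

\bibitem{Os1}
D. Osin, {\em On acylindrical hyperbolicity of groups with positive first
$\ell^2$-Betti number}, Bull. Lond. Math. Soc. {\bf 47} (2015), 725--730.

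\bibitem{Os2}
D. Osin, {\em Groups acting acylindrically on hyperbolic spaces},
Proceedings of the International Congress of Mathematicians (Rio de
Janeiro, 2018), Vol. II, World Scientific, 2018.

\bibitem{OT}
D. Osin, A. Thom, {\em Normal generation and $\ell^2$-Betti numbers of
groups}, Math. Ann. {\bf 355} (2013), 1331--1347.

\bibitem{S}
R. Sauer, {\em $L^2$-Betti numbers of discrete measured groupoids},
Internat. J. Algebra Comput. {\bf 15} (2005), 1169--1188.

\bibitem{Se}
J.-P. Serre, {\em Trees}. Springer-Verlag, Berlin, 1980.

\end{thebibliography}
\end{document}
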